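\documentclass{amsart}
\usepackage{amssymb}

\let\sma\wedge
\newcommand{\hsma}{\mathbin{\hat\wedge}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\oR}{\mathcal{R}}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\hoeq}{hoeq}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\End}{End}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\term}[1]{\textit{#1}}

\begin{document}

\title{Localizations between the two chromatic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
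For $p\geq 7$ there are $2^{\aleph_{0}}$ smashing localizations between
$L_{3}^{f}$ and $L_{3}$, and the Bousfield lattice of spectra has exactly
$2^{2^{\aleph_{0}}}$ elements.
\end{abstract}

\maketitle

\section{Introduction}

Waldhausen's plan~\cite{Wal} for assembling $K(\bS_{(p)})$ from chromatic
pieces comes in two forms, one for the finite localizations $L_{n}^{f}$ and
one for the $E(n)$-localizations $L_{n}$. Blumberg, Mandell, and
Yuan~\cite{BMY} proved that the second tower converges in $p$-complete
$TC$; see~\cite{Ko} for a recent account of the conjectures in $K$-theory.
Burklund, Hahn, Levy, and Schlank~\cite{BHLS} showed that the two towers
differ for $n\geq 2$. Their tool was $K$-theory itself: the $K$-theory of
one stage detects the difference at the next. At height two, the difference
is accounted for by a single Galois tower, since $K(2)$-localization of
$T(2)$-local spectra is cyclotomic completion~\cite{JS}.

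We use $K$-theory at height two to show that at height three the gap between
the towers is as large as it could be.

\begin{thm}\label{main:smash}
For $p\geq 7$, the map $L_{3}^{f}\to L_{3}$ factors through $2^{\aleph_{0}}$
distinct smashing localizations.
\end{thm}

\begin{thm}\label{main:lattice}
The Bousfield lattice of spectra has cardinality $2^{2^{\aleph_{0}}}$. For
$p\geq 7$, this many classes lie between $\langle K(3)\rangle$ and
$\langle T(3)\rangle$.
\end{thm}

Both numbers meet the known upper bounds. A smashing localization is
determined by an ideal of maps between finite spectra~\cite{Krause}, so there
are at most $2^{\aleph_{0}}$ of them. Ohkawa's theorem that Bousfield classes
form a set gives the bound $2^{2^{\aleph_{0}}}$~\cite{Ohkawa,DP1}. To our
knowledge, the best previous lower bound for the Bousfield lattice was
$2^{\aleph_{0}}$, from wedges of Morava $K$-theories, although Dwyer and
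Palmieri~\cite{DP2} showed that the upper bound is attained in the derived
category of a certain countable ring. Both theorems rest on the following
one.

\begin{thm}\label{main:family}
For $p\geq 7$, there are $L_{3}^{f}$-local, $E(3)$-acyclic spectra $Z_{c}$,
indexed by $c\in\bZ_{p}$, such that $Z_{c}\sma Z_{c'}\simeq 0$ if and only if
$c\neq c'$.
\end{thm}

The spectrum $Z_{c}$ is cut out of the $T(3)$-local $K$-theory of a twisted
polynomial ring $E_{2}[t;g_{c}]$, where $g_{c}$ is a noncentral element of
the Morava stabilizer group. There are two steps. The first is a K\"unneth
formula for such terms, valid at all positive heights, which reduces the
smash product $Z_{c}\sma Z_{c'}$ to the question of whether powers of $g_{c}$
and $g_{c'}$ are conjugate. (See Section~\ref{sec:kunneth}.) It combines the
purity theorem~\cite{LMMT,CMNN} with the splitting of the $A$-theory of a
suspension~\cite{CCGH}. The reduction to suspension spectra by periodic
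self-maps is in the spirit of Kuhn~\cite{KuhnAQ}.

The second step is to show that $Z_{c}$ is nonzero. (See
Section~\ref{sec:LQ}.) Here we follow the strategy of~\cite{BHLS}, which sets
a Lichtenbaum-Quillen property against cyclotomic redshift~\cite{BMCSY}. That
paper treats Adams operations on $BP\langle n\rangle$, which are central. For
noncentral elements we verify the two conditions of Hahn and
Wilson~\cite{HW} directly, using the relation $v_{n+1}=t\mu$ of Ausoni and
Rognes~\cite{AR}. This requires a Smith-Toda complex, which is the source of
the restrictions on the prime and the height. Section~\ref{sec:proofs}
assembles the proofs. We do not address the convergence of either tower in
$K$-theory.

\subsection*{Conventions}
We work in the $\infty$-category of $p$-local spectra, with unit $\bS$. Ring
means $E_{1}$-ring, commutative ring means $E_{\infty}$-ring, and group
actions are Borel. We write $\bT$ for the circle group,
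$\Gamma_{k}=\bZ/p^{k}$, and $\Gamma_{k,l}=p^{k}\bZ/p^{l}\bZ$. A spectrum is
$d$-truncated if its homotopy vanishes above degree $d$.

We fix $n\geq 1$, put $L=L_{T(n+1)}$, and write $\hsma$ for the
$T(n+1)$-local smash product. Colimits of $T(n+1)$-local spectra are
localized. By Kuhn's theorem~\cite{KuhnTate}, the norm map for a finite group
is an equivalence in the $T(n+1)$-local category. Homotopy fixed points of
finite groups therefore commute there with colimits and with smashing by a
fixed spectrum.

\section{$TR$ of a bimodule and its Frobenius tower}\label{sec:review}

This section recalls $TR$ with coefficients~\cite{LM,KMN} and relates it to
$K$-theory.

A \term{pair} $(R,M)$ is a connective ring $R$ with a connective bimodule
$M$. It is \term{connected} if $\pi_{0}M=0$. Pairs form a symmetric monoidal
category under the smash product. For an automorphism $g$ of $R$, we write
$R^{g}$ for the bimodule $R$ with right action twisted by $g$. The spectrum
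\[
H_{l}=H_{l}(R;M)=THH(R;M^{\sma_{R}p^{l}})
\]
has an action of $\Gamma_{l}$ by rotation, and the Tate diagonal gives a
$\Gamma_{l}$-equivariant Frobenius map
$\varphi\colon H_{l}\to H_{l+1}^{tC_{p}}$. The functors $H_{l}$ are symmetric
monoidal, and $\varphi$ is compatible with products.

\begin{defn}
A \term{tower} $P$ is a sequence of spectra $P_{k}$ with $\Gamma_{k}$-action,
for $k\geq 0$, with $\Gamma_{k+1}$-equivariant maps $P_{k}\to P_{k+1}$. The
tower $TR_{\bullet}(R;M)$ is given by
\[
TR_{k}(R;M)=\hoeq\Bigl(\varphi,\can\colon
\prod_{l\geq k}H_{l}^{h\Gamma_{k,l}}\rightrightarrows
\prod_{l\geq k}(H_{l+1}^{tC_{p}})^{h\Gamma_{k,l}}\Bigr),
\]
with the residual actions and the restriction maps
$F\colon TR_{k}\to TR_{k+1}$.
\end{defn}

Thus $TR_{k}(R;M)$ is the $p$-typical $TR$ of $R$ with coefficients in
$M^{\sma_{R}p^{k}}$, and $TR_{\bullet}$ is a lax symmetric monoidal functor
from pairs to towers. The Tate orbit lemma~\cite[I.2.1]{NS} gives
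$\Gamma_{k}$-equivariant cofiber sequences
\begin{equation}\label{eq:V}
(TR_{k+1})_{hC_{p}}\xrightarrow{\,V\,}TR_{k}\longrightarrow H_{k}
\end{equation}
in which $FV\colon (TR_{k+1})_{hC_{p}}\to (TR_{k+1})^{hC_{p}}$ is the norm
map; compare~\cite{AN}. Iterating, $TR_{k}$ has a filtration with layers
$(H_{l})_{h\Gamma_{k,l}}$, and this filtration is complete:
\begin{equation}\label{eq:complete}
\holim_{j}(TR_{j})_{h\Gamma_{k,j}}\simeq 0.
\end{equation}
For a connected pair, $H_{l}$ is $p^{l}$-connective. Hence $TR_{k}$ is
$p^{k}$-connective on connected pairs and preserves their filtered colimits.
From~\eqref{eq:V} and Kuhn's theorem we get the following descent statement.

\begin{prop}\label{prop:descent}
If every $H_{l}(R;M)$ is $T(n+1)$-acyclic, then
$LTR_{0}\to (LTR_{k})^{h\Gamma_{k}}$ is an equivalence for all $k$.
\end{prop}

The hypothesis holds whenever $M$ is $T(n+1)$-acyclic.

The tower can also be obtained from a tower of pairs. Let $Q_{k}$ be the pair
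consisting of the function ring $\bS^{\Gamma_{k}}$ and its bimodule twisted
by translation by $1$. The spectrum $H_{l}(Q_{k})$ is zero for $l<k$, and is
$\bS^{\Gamma_{k}}$ with the translation action for $l\geq k$. It follows that
there is an equivalence of towers
\begin{equation}\label{eq:quiver}
TR_{k}(R;M)\simeq TR_{0}((R,M)\sma Q_{k}),
\end{equation}
where $\Gamma_{k}$ acts on $Q_{k}$ by translation.

Let $\bZ$ act on $TR_{k}$ through $\Gamma_{k}$, and put
\[
N(R;M)=\Fib\bigl(TR_{0}\longrightarrow(\colim_{k}TR_{k})^{h\bZ}\bigr).
\]
For a connected pair the colimit is zero, so $N(R;M)\simeq TR_{0}(R;M)$.

\begin{prop}\label{prop:nil}
The spectrum $\Sigma LN(R;M)$ is naturally a retract of $LK(T_{R}M)$, where
$T_{R}M$ is the tensor algebra.
\end{prop}

\begin{proof}
For connective rings, $LK\to LTC$ is an equivalence because
$n+1\geq 2$~\cite{LMMT}. The weights that are powers of $p$ span a
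$p$-cyclotomic summand
\[
Y=\bigvee_{l\geq 0}\bT_{+}\sma_{\Gamma_{l}}H_{l}
\]
of $THH(T_{R}M)$, with Frobenius induced by $\varphi$. Let $\hat Y$ be the
corresponding product. The formula of~\cite{NS} for $TC$ gives
$TC(\hat Y)\simeq\Sigma TR_{0}$ after $p$-completion~\cite{KMN}.

Let $Y_{k}$ and $\hat Y_{k}$ be the same constructions for $(R,M)\sma Q_{k}$.
Since $Y_{k}$ has no summands with $l<k$, we have $\colim Y_{k}\simeq 0$. As a
spectrum,
\[
\hat Y_{k}/Y_{k}\simeq(\bar H\sma\bS^{\Gamma_{k}})_{h\bZ},
\qquad \bar H=\prod_{l}H_{l}\Big/\bigvee_{l}H_{l},
\]
where the orbits are for the diagonal action and the tower structure comes
from $\bS^{\Gamma_{k}}$. The unit
$\bS\to(\colim\bS^{\Gamma_{k}})^{h\bZ}$ is an equivalence mod $p$. Therefore
\[
Y\longrightarrow\hat Y\longrightarrow(\colim_{k}\hat Y_{k})^{h\bZ}
\]
is a fiber sequence mod $p$. The functor $TC/p$ preserves colimits of
connective cyclotomic spectra~\cite[Thm.~G]{CMM}, so
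$LTC(Y)\simeq\Sigma LN(R;M)$ by~\eqref{eq:quiver}.
\end{proof}

The purity theorem~\cite{LMMT,CMNN} states that a map of rings that is a
$T(n)\vee T(n+1)$-equivalence induces an equivalence on $LK$. It has the
following consequence.

\begin{cor}\label{cor:purity}
A map of pairs that is a $T(n)\vee T(n+1)$-equivalence on rings and on
bimodules induces an equivalence on $LN$. If the pairs are connected, it
induces an equivalence on every $LTR_{k}$.
\end{cor}

\section{The purity theorem and a K\"unneth formula for $TR$}
\label{sec:kunneth}

In this section $p$ and $n\geq 1$ are arbitrary, and $\otimes$ denotes the
$T(n)$-local smash product. For a tower $P$, let
\[
P^{\sharp}_{k}=\colim_{j\geq k}(LP_{j})^{h\Gamma_{k,j}}.
\]
We call $P$ \term{negligible} if $P^{\sharp}_{k}\simeq 0$ for all $k$. A
\term{$\sharp$-equivalence} is a map with negligible cofiber.

A $T(n)$-local ring $S$ is \term{separable} if it is a retract of
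$S\otimes S$ as a bimodule. For a $T(n)$-local ring $S$ and a $T(n)$-local
bimodule $B$, we put
\[
P(S;B)=TR_{\bullet}(\tau_{\geq 0}S;\tau_{\geq 1}B).
\]
We prove the following theorem.

\begin{thm}\label{thm:kunneth}
Let $S$ and $S'$ be $T(n)$-local filtered colimits of separable rings, and
let $B$ and $B'$ be $T(n)$-local bimodules over them. The product map
\[
P(S;B)\sma P(S';B')\longrightarrow P(S\otimes S';B\otimes B')
\]
is a $\sharp$-equivalence.
\end{thm}

We begin with a formal property of negligible towers.

\begin{prop}\label{prop:ideal}
Negligible towers are closed under colimits and under smash product with an
arbitrary tower.
\end{prop}

\begin{proof}
Kuhn's theorem shows that $P\mapsto P^{\sharp}_{k}$ preserves colimits.
Together with cofinality, it also gives
\[
(P\sma P')^{\sharp}_{k}
\simeq\colim_{i\geq k}\colim_{j\geq i}(P_{j}\hsma P'_{i})^{h\Gamma_{k,j}}
\simeq\colim_{i\geq k}(P^{\sharp}_{i}\hsma P'_{i})^{h\Gamma_{k,i}}.\qedhere
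\]
\end{proof}

Let $W$ be a connected based space, which we identify with its suspension
spectrum. The diagonal maps make the spectra $H_{k}(\bS;W)=W^{\sma p^{k}}$
into a tower $D(W)$. The diagonals lift the Frobenius maps, and so they
define a map of towers $D(W)\to TR_{\bullet}(\bS;W)$. This map
splits~\eqref{eq:V} and is compatible with products.

\begin{prop}\label{prop:spaces}
The map $D(W)\to TR_{\bullet}(\bS;W)$ is a $\sharp$-equivalence.
\end{prop}

\begin{proof}
Let $q\colon TR_{\bullet}\to C$ be the cofiber. The composite
$qV\colon(TR_{j+1})_{hC_{p}}\to C_{j}$ is an equivalence, so $C_{j}$ is
$p^{j+1}$-connective. Define $\Gamma_{j}$-equivariant maps
\[
f_{j}=q_{hC_{p}}\circ(qV)^{-1}\colon C_{j}\longrightarrow(C_{j+1})_{hC_{p}}.
\]
Since $FV$ is the norm, the structure map $C_{j}\to C_{j+1}^{hC_{p}}$ is
$f_{j}$ followed by the norm. The norms are equivalences after localization.
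Hence $C^{\sharp}_{k}$ is the localization of the colimit of the spectra
$(C_{j})_{h\Gamma_{k,j}}$ along the maps induced by the $f_{j}$. This colimit
is zero by connectivity.
\end{proof}

\begin{prop}\label{prop:acyclic}
If $L_{n}^{f}M\simeq 0$, then $TR_{\bullet}(\bS;\tau_{\geq 1}M)$ is
negligible.
\end{prop}

\begin{proof}
By passing to filtered colimits, we may assume that $M$ is finite of type at
least $n+1$. Let $\bar\rho$ be the reduced real regular representation of
$C_{p}$. Kuhn's theorem gives
\[
\colim_{s}(S^{s\bar\rho}\sma L\End(M))^{hC_{p}}
\simeq(L\End(M))^{tC_{p}}\simeq 0,
\]
so $LM\to S^{s\bar\rho}\sma LM$ is equivariantly null for some $s$.

A high iterate of a $v_{n+1}$-self-map gives a
$T(n)\vee T(n+1)$-equivalence $W\to\tau_{\geq 1}M$, where
$W=\Sigma^{d}M$ is the $s$-fold suspension of a connected space. The diagonal
$W\to W^{\sma p}$ factors through $W\to S^{s\bar\rho}\sma W$, so its
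localization is $C_{p}$-equivariantly null. The multiplicative norm from
$C_{p}$ to $\Gamma_{k+1}$ carries this map to the structure map
$LD(W)_{k}\to LD(W)_{k+1}$. It carries zero to zero, so that structure map is
equivariantly null. Thus $D(W)$ is negligible. Now apply
Proposition~\ref{prop:spaces} and Corollary~\ref{cor:purity}.
\end{proof}

\begin{prop}\label{prop:invariance}
A $T(n)$-equivalence of connected spectra induces a $\sharp$-equivalence on
$TR_{\bullet}(\bS;-)$.
\end{prop}

\begin{proof}
For a connected spectrum $M$, let $M'\to M\to M''$ be the fiber sequence with
$M''=L_{n}^{f}M$, and consider the square of tensor algebras over $\bS$
\[
\begin{array}{ccc}
TM'&\longrightarrow&TM\\
\downarrow&&\downarrow\\
\bS&\longrightarrow&TM''.
\end{array}
\]
For any ring $R$, the fiber of $K(R)\to K(L_{n}^{f}R)$ is the $K$-theory of
the thick subcategory generated by $R\sma U$, where $U$ is a finite complex
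of type $n+1$. The horizontal maps induce equivalences on these
subcategories, and the vertical maps are $L_{n}^{f}$-equivalences. So
$K$-theory takes the square to a cartesian square.

Apply this with $M^{\sma p^{k}}$ in place of $M$. Purity and
Proposition~\ref{prop:nil} show that
\[
LTR_{\bullet}(\bS;\tau_{\geq 1}M')\longrightarrow LTR_{\bullet}(\bS;M)
\longrightarrow LTR_{\bullet}(\bS;\tau_{\geq 1}M'')
\]
is a fiber sequence of towers. The first term is negligible by
Proposition~\ref{prop:acyclic}. The last inverts $T(n)$-equivalences in $M$
by Corollary~\ref{cor:purity}.
\end{proof}

\begin{prop}\label{prop:sphere}
For connected spectra $M$ and $M'$, the product map
\[
TR_{\bullet}(\bS;M)\sma TR_{\bullet}(\bS;M')\longrightarrow
TR_{\bullet}(\bS;M\sma M')
\]
is a $\sharp$-equivalence.
\end{prop}

\begin{proof}
For connected spaces this follows from Propositions~\ref{prop:ideal}
and~\ref{prop:spaces}, because $D(W)\sma D(W')\simeq D(W\sma W')$. In each
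variable, the assertion is preserved by filtered colimits and is invariant
under $T(n)$-equivalence. Every spectrum $M$ receives a $T(n)$-equivalence
from $\Fib(M\to L_{n-1}^{f}M)$, which is a filtered colimit of finite spectra
$U$ of type at least $n$. A high iterate of a $v_{n}$-self-map of $U$ gives a
$T(n)$-equivalence from a connected space to $\tau_{\geq 1}U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kunneth}]
By Corollary~\ref{cor:purity}, $LP(S;B)$ preserves filtered colimits in $S$
when $B$ is held fixed. So we may assume that $S$ and $S'$ are separable.
Then $B$ is a retract of the bimodule $S\otimes B$, which has the left action
of the first factor and the right action of the second. It suffices to treat
$S\otimes B$ and $S'\otimes B'$.

Put $R=\tau_{\geq 0}S$ and $M=\tau_{\geq 1}B$, and consider the maps of pairs
\[
(\bS,M)\longrightarrow(R,R\sma M)\longrightarrow
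(R,\tau_{\geq 1}(S\otimes B)).
\]
The first is an equivalence on each $H_{l}$, by cancelling the copies of $R$
in the cyclic smash product. The second is an equivalence on $LTR_{\bullet}$
by Corollary~\ref{cor:purity}. The same holds for $S'$ and for the product of
the two pairs. The theorem now follows from Proposition~\ref{prop:sphere}.
\end{proof}

\section{The Lichtenbaum-Quillen property and $TR(e;e^{g})$}\label{sec:LQ}

From now on $n=2$ and $p\geq 7$, so that $L=L_{T(3)}$. Let
$\bF=\bF_{p^{2}}$, let $\oO=W(\bF)$, and let $E$ be the Lubin-Tate spectrum
of the height two Honda formal group over $\bF$. The extended stabilizer
group $\bG$ contains $\oO^{\times}$ and acts on the commutative ring $E$. The
connective cover $e=\tau_{\geq 0}E$ has $\pi_{*}e=\oO[[u_{1}]][u]$, with
$|u|=2$.

Fix $g\in 1+p\oO$ with $g\notin\bZ_{p}$. In this section $H_{l}$ and $TR_{k}$
refer to the pair $(e,e^{g})$, so they are commutative rings. We prove the
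following theorem.

\begin{thm}\label{thm:nonzero}
The ring $LTR_{0}$ is nonzero, and the homotopy limit of the spectra
$LTR_{k}$ along the maps $V$ is zero.
\end{thm}

Since $p\geq 7$, the Smith-Toda complex $V(2)$ is a homotopy commutative and
associative ring spectrum, with a class $v=v_{3}$ of degree $2p^{3}-2$ that
is detected by the Milnor primitive $Q_{3}$; see~\cite{Toda,AKACHR}. We also
write $v$ for the associated self-map. Computing with
$v_{1}=u_{1}u^{p-1}$ and $v_{2}=u^{p^{2}-1}$ shows that $V(2)\sma e$ is
$(2p^{2}+2p)$-truncated.

The first proposition lets us check truncatedness at the residue field.

\begin{prop}\label{prop:nakayama}
Let $Y$ be a finite extension of $H_{l}$-modules of the form $V(2)\sma Y'$.
If $Y\sma_{e}\bF$ is $d$-truncated, then so is $Y$.
\end{prop}

\begin{proof}
The elements $p$ and $u$ act nilpotently on $\pi_{*}Y$, and we claim that
$u_{1}$ does too. If $g^{p^{l}}$ acted trivially on $\bF[[u_{1}]]$, it would
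extend to an automorphism of the universal deformation over this ring. The
generic fiber has height one, so $g^{p^{l}}$, and hence $g$, would lie in
$\bZ_{p}$. Thus $g^{p^{l}}u_{1}-u_{1}$ is nonzero mod $p$, and is a unit times
a power of $u_{1}$ mod $p$. It maps to zero in
$\pi_{0}H_{l}=\pi_{0}THH(e;e^{g^{p^{l}}})$, which proves the claim.

Suppose that an element $x$ of nonnegative degree acts nilpotently on
$\pi_{*}Y$ and that $Y/x$ is $d$-truncated. Then $x$ is injective above
degree $d$, so $Y$ is $d$-truncated. Apply this to $p$, $u_{1}$, and $u$ in
turn.
\end{proof}

The ring $H_{l}\sma_{e}\bF\simeq THH(e;\bF)$ does not depend on $l$. To
analyze it, we use the map of pairs
\begin{equation}\label{eq:residue}
(e,\bF)\longrightarrow(\bF,\bF\sma_{e}\bF),
\end{equation}
which is an equivalence on all the cyclic smash products. The Postnikov
filtration of $\bF\sma_{e}\bF$ is finite, and its layers are finite sums of
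shifts of the diagonal bimodule $\bF$. Recall also that
$\pi_{*}THH(\bF)=\bF[\mu_{0}]$ with $|\mu_{0}|=2$, and that
$THH(\bF)\to THH(\bF)^{tC_{p}}$ is a connective cover~\cite[\S IV.4]{NS}.

\begin{prop}\label{prop:segal}
There is an integer $d$, independent of $l$, such that the fiber of
$\varphi\colon V(2)\sma H_{l}\to V(2)\sma H_{l+1}^{tC_{p}}$ is $d$-truncated.
\end{prop}

\begin{proof}
The source and target of the map
\[
THH(R;M)\longrightarrow THH(R;M^{\sma_{R}p})^{tC_{p}}
\]
are exact in $M$ and lax symmetric monoidal in the pair. Killing $p$,
$u_{1}$, and $u$ in $M=e^{g^{p^{l}}}$ therefore identifies
$\varphi\sma_{e}\bF$ with this map for $(e,\bF)$. By~\eqref{eq:residue}, its
fiber is a finite extension of shifts of the fiber for $(\bF,\bF)$, which is
bounded above. Now apply Proposition~\ref{prop:nakayama}.
\end{proof}

Let $\lambda$ be the standard complex representation of $\bT$, and let
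$a\colon S^{0}\to S^{\lambda}$ be the inclusion, whose fiber is $\bT_{+}$.

\begin{prop}\label{prop:mu}
Put $Y=V(2)\sma H_{l}$. The self-map $v$ of $Y$ factors
$\Gamma_{l}$-equivariantly as
\[
\Sigma^{|v|}Y\xrightarrow{\,a\,}\Sigma^{|v|}S^{\lambda}\sma Y
\xrightarrow{\,\mu\,}Y,
\]
where the cofiber $Y/\mu$ is $d$-truncated for some $d$ independent of $l$.
\end{prop}

\begin{proof}
Let $b=\tau_{\geq 0}(e^{h\bZ})$, where $\bZ$ acts through $g$. The spectrum
$V(2)\sma b$ is $(2p^{2}+2p)$-truncated, so $v$ has a unique null homotopy
there. The null homotopy extends $v$ along $a$ to a $\bT$-equivariant map
\[
\Sigma^{|v|}S^{\lambda}\longrightarrow V(2)\sma THH(b).
\]
The map of pairs $(b,b)\to(e,e^{g})$ gives $\Gamma_{l}$-equivariant ring maps
$THH(b)\to H_{l}$, and we define $\mu$ by multiplication. Its underlying map
is multiplication by the image of a class
$\bar\mu\in V(2)_{2p^{3}}THH(b)$.

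We claim that $\bar\mu$ maps to a unit multiple of $\mu_{0}^{p^{3}}$ under
$V(2)\sma THH(b)\to THH(\bF)$. This is the calculation
behind~\cite[4.8]{AR}; see also~\cite[App.~A]{HW}. By uniqueness of the null
homotopy, we may replace $b$ by $\bF_{p}$. The null homotopy gives a map from
the mapping cone of $v\colon S^{|v|}\to V(2)$ to $V(2)\sma\bF_{p}$. Let $y$
be the homology class carried by its top cell. Up to sign, the Hurewicz image
of $\bar\mu$ is $\sigma y$, where $\sigma$ is the circle operator. Since
$Q_{3}$ detects $v$, the class $y$ is a unit multiple of $\bar\tau_{3}$
modulo decomposables. The ring map
\[
\pi_{*}(\bF_{p}\sma V(2)\sma THH(\bF_{p}))\longrightarrow\pi_{*}THH(\bF_{p})
\]
kills the positive-degree classes coming from
$\bF_{p}\sma V(2)\sma\bF_{p}$. Since $\sigma$ is a derivation, it also kills
$\sigma$ of the decomposables. B\"okstedt's relation
$\sigma\bar\tau_{3}=(\sigma\bar\tau_{0})^{p^{3}}$ now gives the claim.

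By~\eqref{eq:residue}, there is a multiplicative spectral sequence
\[
\bF[\mu_{0}]\otimes_{\bF}\pi_{*}(\bF\sma_{e}\bF)\Longrightarrow
\pi_{*}THH(e;\bF)
\]
with finitely many rows. Some power of $\mu_{0}$ therefore survives, and
$V(2)_{*}THH(e;\bF)$ is a finite module over the polynomial ring on a lift of
that power. The map from $V(2)_{*}THH(e;\bF)$ to $\bF[\mu_{0}]$ has nilpotent
kernel. By the claim, $V(2)_{*}THH(e;\bF)$ is then finite over
$\bF[\bar\mu]$, so multiplication by $\bar\mu$ is bijective in high degrees.
The image of $\bar\mu$ lies in a fixed finite group, so the bound can be
chosen independently of $l$. Apply Proposition~\ref{prop:nakayama} to
$Y/\mu$.
\end{proof}

\begin{prop}\label{prop:LQ}
There is an integer $d$ such that $V(2)/v\sma TR_{k}$ is $d$-truncated for
all $k$.
\end{prop}

\begin{proof}
Smash the equalizer defining $TR_{k}$ with $V(2)/v$. Products and homotopy
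fixed points preserve truncatedness. So by Proposition~\ref{prop:segal},
$\varphi$ is an isomorphism on homotopy groups above a fixed degree.

For $l>k$, Proposition~\ref{prop:mu} gives a map $Y/v\to Y/\mu$. Its fiber is
a shift of $\bT_{+}\sma Y$, so it is an equivalence on $C_{p}$-Tate
constructions. Thus the map $\can$ on $(Y/v)^{h\Gamma_{k,l}}$ factors through
$(Y/\mu)^{h\Gamma_{k,l}}$, and is zero on homotopy groups above a fixed
degree. Hence $\varphi-\can$ is an isomorphism above a fixed degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonzero}]
By cofinality and~\eqref{eq:complete},
\[
\holim_{k}TR_{k}\simeq\holim_{k}\holim_{j\geq k}(TR_{j})_{h\Gamma_{k,j}}
\simeq 0.
\]
Proposition~\ref{prop:LQ} shows that $V(2)_{*}TR_{k}\to V(2)_{*}LTR_{k}$ is
an isomorphism above a degree independent of $k$. So
$V(2)\sma\holim LTR_{k}$ is bounded above. Since $v$ acts invertibly on it,
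it is zero. This proves the second assertion.

Suppose that $LTR_{0}\simeq 0$. Then some power $v^{m}$ vanishes in
$V(2)_{*}TR_{0}$, and hence in every $V(2)_{*}TR_{k}$. Let
\[
r=\tau_{\geq 0}(E\sma\End(V(1))),
\]
an $e$-algebra with finite homotopy groups and a compatible action of $g$.
The spectrum $TR_{0}(r;r^{g^{p^{k}}})$ is a $TR_{k}$-module, so $v^{m}$ kills
its $V(2)$-homology.

For each $s$, the automorphism $g^{p^{k}}$ of the ring $\tau_{\leq s}r$ is
homotopic to the identity when $k$ is large. Indeed, by continuity it acts
trivially on the homotopy groups for large $k$. An automorphism of
$\tau_{\leq s}r$ that is trivial on $\tau_{\leq s-1}r$ and on $\pi_{s}r$
comes from a derivation with values in $\Sigma^{s}\pi_{s}r$, so it has
$p$-power order, and we conclude by induction on $s$.

By the filtration~\eqref{eq:V}, replacing a pair by its $s$-truncation does
not change $TR_{0}$ in degrees below $s-1$. Letting $s$ and $k$ grow, we find
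that $v^{m}$ kills $V(2)_{*}TR_{0}(r;r)$. After $p$-completion, $TC(r)$ is
the fiber of a self-map of $TR_{0}(r;r)$, so $LK(r)\simeq LTC(r)\simeq 0$.

On the other hand, $K(E\sma\End(V(1)))$ is the fiber of
$K(E)\to K(L_{1}^{f}E)$, so purity gives $LK(r)\simeq LK(E)$. This is nonzero
by Yuan's theorem~\cite{Yuan} that $L_{T(n+1)}K(E_{n})\not\simeq 0$, and we
have a contradiction.
\end{proof}

\section{Cyclotomic redshift and the spectra $Z_{c}$}\label{sec:proofs}

We now prove the theorems of the introduction. Choose a unit
$\iota\in\oO$ of trace zero, and for $c\in\bZ_{p}$ put
\[
g_{c}=\exp\bigl(p+p(1+pc)\iota\bigr)\in 1+p\oO.
\]
Each $g_{c}$ has norm $\exp(2p)$, a topological generator of $1+p\bZ_{p}$.
The centralizer of $g_{c}^{p^{l}}$ in $\bG$ is $\oO^{\times}$. Comparing
reduced characteristic polynomials shows that $g_{c}^{p^{l}}$ and
$g_{c'}^{p^{l}}$ are conjugate in $\bG$ only if $c=c'$. Define
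\[
P^{c}=P(E;E^{g_{c}}),\qquad X_{c}=LP^{c}_{0},\qquad
\oR_{c}=LTR_{0}(e;e^{g_{c}}).
\]
The tower $P^{c}$ is a module over $TR_{\bullet}(e;e^{g_{c}})$, and the
discrete group $\oO^{\times}$ acts on both.

At each height $h$, Carmeli, Schlank, and Yanovski~\cite{CSY} construct
faithful $(\bZ/p^{k})^{\times}$-Galois extensions
$\bS_{T(h)}[\omega_{p^{k}}]$ of the $T(h)$-local sphere. At height two these
map to $E$, with $\oO^{\times}$ acting through the norm or its inverse,
according to convention. The cyclotomic redshift
theorem~\cite[Thm.~B, 4.11]{BMCSY} gives equivariant equivalences of
commutative rings
\[
LK(\bS_{T(2)}[\omega_{p^{k}}])\simeq
LK(\bS_{T(2)})\hsma\bS_{T(3)}[\omega_{p^{k}}],
\]
compatible as $k$ varies.

Let $\Omega_{k}$ be the $\Gamma_{k}$-Galois subextension of
$\bS_{T(3)}[\omega_{p^{k+1}}]$, and let $\Omega_{\infty}=\colim\Omega_{k}$.
Write $\chi\colon\oO^{\times}\to\bZ_{p}=\lim\Gamma_{k}$ for the surjection
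determined by the action at height two, and put
\[
\Phi=\Fib(L\bS\to\Omega_{\infty}^{h\bZ}).
\]
This is the fiber of cyclotomic completion~\cite{BCSY}. The Galois condition
gives $\Phi\hsma\Omega_{\infty}\simeq 0$. It follows that
$\Phi\hsma\Phi\simeq\Phi$, and, since $K(3)_{*}\Omega_{\infty}\neq 0$, that
$\Phi$ is $K(3)$-acyclic.

\begin{prop}\label{prop:galois}
For one choice of generators of the Galois groups, independent of $c$, there
are equivalences of towers
\[
LTR_{\bullet}(e;e^{g_{c}})\simeq\oR_{c}\hsma\Omega_{\bullet},\qquad
LP^{c}\simeq X_{c}\hsma\Omega_{\bullet}.
\]
They preserve products, and an element $z\in\oO^{\times}$ acts on
$\Omega_{\bullet}$ by $\chi(z)$.
\end{prop}

\begin{proof}
Let $b_{k}$ be the connective cover of $\bS_{T(2)}[\omega_{p^{k+1}}]$. The
element $g_{c}$ generates an action of $\Gamma_{k}$ on $b_{k}$ that does not
depend on $c$. The homotopy fixed points of the diagonal action on
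$b_{k}\sma\bS^{\Gamma_{k}}$ are again $b_{k}$. We obtain an
$\oO^{\times}$-equivariant map of towers of pairs
\[
(b_{k},b_{k})\longrightarrow(e,e^{g_{c}})\sma Q_{k},
\]
where translation on $Q_{k}$ corresponds to the Galois action on the source.
Cyclotomic redshift, purity, the trace, and~\eqref{eq:quiver} give maps of
towers of commutative rings
\[
\Omega_{k}\longrightarrow LK(b_{k})\longrightarrow LTR_{0}(b_{k};b_{k})
\longrightarrow LTR_{k}(e;e^{g_{c}}).
\]
Both towers in the statement are thus modules over $\Omega_{\bullet}$. The
result follows from Galois descent for modules and
Proposition~\ref{prop:descent}.
\end{proof}

\begin{prop}\label{prop:Xnonzero}
The map $X_{c}\to\oR_{c}$ is equivalent to $\Phi\hsma\oR_{c}\to\oR_{c}$, and
$X_{c}$ is nonzero.
\end{prop}

\begin{proof}
Corollary~\ref{cor:purity} gives $X_{c}\simeq LN(e;e^{g_{c}})$, which is
$\Phi\hsma\oR_{c}$ by Proposition~\ref{prop:galois}.

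Because $FV$ is the norm, the maps $V$ on the spectra
$\oR_{c}\hsma\Omega_{k}$ are the Galois traces. The trace pairing makes
$\Omega_{k}$ self-dual, with the traces dual to the
inclusions~\cite[\S6.4]{Rognes}. Theorem~\ref{thm:nonzero} therefore says
that the function spectrum $F(\Omega_{\infty},\oR_{c})$ is zero. If $X_{c}$
were zero, then $\oR_{c}$ would be the fiber of a self-map of
$\oR_{c}\hsma\Omega_{\infty}$, and $F(\oR_{c},\oR_{c})$ would be zero. But
$\oR_{c}$ is nonzero by the same theorem.
\end{proof}

We next apply the K\"unneth formula. Write $C(T,-)$ for continuous functions
on a profinite set $T$, and put $\Lambda=\colim L\bS^{\Gamma_{k}}$. Thus
$V(2)_{*}(Y\hsma\Lambda)\cong C(\bZ_{p},V(2)_{*}Y)$ for $T(3)$-local $Y$,
with discrete coefficients. Since
$(\Omega_{k}\hsma\Omega_{k})^{h\Gamma_{k}}\simeq L\bS^{\Gamma_{k}}$,
Proposition~\ref{prop:galois} identifies $(P^{c}\sma P^{c'})^{\sharp}_{0}$
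with $X_{c}\hsma X_{c'}\hsma\Lambda$.

The ring $E$ is the $T(2)$-local colimit of the finite Galois extensions
$E^{hU}$ of $L_{K(2)}\bS$, for $U$ open and normal in
$\bG$~\cite{DH,Rognes}. These are separable, since $T(2)$-localization and
$K(2)$-localization agree on $E(2)$-local spectra. Theorem~\ref{thm:kunneth}
and Proposition~\ref{prop:descent} now give
\begin{equation}\label{eq:product}
X_{c}\hsma X_{c'}\hsma\Lambda\simeq LTR_{0}(s;\tau_{\geq 1}s^{\theta}),
\end{equation}
where $s=\tau_{\geq 0}L_{K(2)}(E\sma E)$ and $\theta=g_{c}\sma g_{c'}$.

We have $\pi_{0}s=C(\bG,\pi_{0}E)$, where evaluation at $z\in\bG$ is induced
by $x\sma y\mapsto x\cdot z(y)$. The automorphism $\theta$ permutes the
idempotents according to the map $z\mapsto g_{c}^{-1}zg_{c'}$. Suppose that
$T\subset\bG$ is a $\theta$-invariant clopen set on which no $\theta^{p^{l}}$
has a fixed point. Then the corresponding factor $s_{T}$ of $s$ contributes
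nothing to~\eqref{eq:product}. To see this, cover $T$ by finitely many clopen
sets disjoint from their images under $\theta^{p^{l}}$. In the ring
$\pi_{0}H_{l}(s_{T};s_{T}^{\theta})$, each of their idempotents $\epsilon$
satisfies $\epsilon=\epsilon\cdot\theta^{p^{l}}(\epsilon)=0$. So this ring is
zero for every $l$, and so is the tower for the module
$\tau_{\geq 1}s_{T}^{\theta}$.

For $c\neq c'$ we can take $T=\bG$. As $L\bS$ is a retract of $\Lambda$, we
obtain the following.

\begin{prop}\label{prop:orthogonal}
If $c\neq c'$, then $X_{c}\hsma X_{c'}\simeq 0$.
\end{prop}

For the case $c=c'$, let $A=\mu_{p^{2}-1}\times\exp(p\iota\bZ)$. This is a
dense subgroup of the kernel of $\chi$, and we regard it as a discrete group.
Homotopy fixed points for $A$ are a retract of a finite limit, so they
commute with smash products.

\begin{prop}\label{prop:self}
The unit map $X_{c}\to X_{c}\hsma\oR_{c}^{hA}$ is an equivalence.
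\end{prop}

\begin{proof}
Each $\theta^{p^{l}}$ has fixed set $\oO^{\times}$. By the discussion above,
we may replace $s$ in~\eqref{eq:product} by the colimit $s'$ of its factors
corresponding to the neighborhoods $\oO^{\times}U$. The left unit and the
idempotents give a map
\[
e\sma\colim_{U}\bS^{\oO^{\times}/(\oO^{\times}\cap U)}\longrightarrow s'
\]
that intertwines $g_{c}\sma 1$ with $\theta$. It is a $T(2)$-equivalence of
$T(3)$-acyclic rings. Put $G=V(2)_{*}X_{c}$. Using
Corollary~\ref{cor:purity} and the equivalence
$X_{c}\hsma X_{c}\simeq X_{c}\hsma\oR_{c}$, we get an isomorphism
\[
V(2)_{*}(X_{c}\hsma\oR_{c}\hsma\Lambda)\cong C(\oO^{\times},G).
\]

Evaluation at $z\in\oO^{\times}$ is induced by the map of towers
\[
P^{c}\sma TR_{\bullet}(e;e^{g_{c}})\longrightarrow P^{c},\qquad
x\sma y\longmapsto x\cdot z(y).
\]
So by Proposition~\ref{prop:galois}, the action of $A$ on $\oR_{c}$
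corresponds to translation on $\oO^{\times}$, and the unit of $\oR_{c}$
induces
\[
\chi^{*}\colon C(\bZ_{p},G)\longrightarrow C(\oO^{\times},G).
\]
Since $G$ is an $\bF_{p}$-vector space, $\chi^{*}$ is an isomorphism onto the
$A$-invariants, and the higher cohomology of $A$ with these coefficients
vanishes. The map in the statement is therefore an equivalence after smashing
with $\Lambda$, and hence is an equivalence.
\end{proof}

The functor $M_{3}^{f}=\Fib(L_{3}^{f}\to L_{2}^{f})$ is an equivalence from
$T(3)$-local spectra to $L_{3}^{f}$-local, $L_{2}^{f}$-acyclic spectra, and it
carries $\hsma$ to $\sma$. We put $Z_{c}=M_{3}^{f}X_{c}$.

\begin{proof}[Proof of Theorem~\ref{main:family}]
The spectrum $Z_{c}$ is $E(3)$-acyclic because $\Phi$ is $K(3)$-acyclic. For
$c\neq c'$, apply Proposition~\ref{prop:orthogonal}. For $c=c'$, the spectrum
$X_{c}\hsma X_{c}\simeq\Phi\hsma\oR_{c}\hsma\oR_{c}$ has $X_{c}$ as a retract,
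and is nonzero by Proposition~\ref{prop:Xnonzero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:lattice}]
For $I\subset\bZ_{p}$, the Bousfield class of
$K(3)\vee\bigvee_{c\in I}Z_{c}$ lies between $\langle K(3)\rangle$ and
$\langle T(3)\rangle$. The spectrum $Z_{c}$ is acyclic for it exactly when
$c\notin I$. This gives $2^{2^{\aleph_{0}}}$ distinct classes, and there are
no more by~\cite{Ohkawa,DP1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:smash}]
Let $\Phi_{c}$ be the fiber of $\Phi\to\Phi\hsma\oR_{c}^{hA}$. It is
$K(3)$-acyclic and satisfies $\Phi_{c}\hsma\Omega_{\infty}\simeq 0$.
Proposition~\ref{prop:self} gives $\Phi_{c}\hsma\oR_{c}\simeq 0$. The cofiber
of $\Phi_{c}\to L\bS$ is an extension of $\Omega_{\infty}^{h\bZ}$ by
$\Phi\hsma\oR_{c}^{hA}$, so its smash product with $\Phi_{c}$ is zero. By
Proposition~\ref{prop:orthogonal}, so is its smash product with $X_{c'}$ for
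$c'\neq c$.

Let $S_{c}$ be the cofiber of the composite
\[
M_{3}^{f}\Phi_{c}\longrightarrow M_{3}^{f}\bS\longrightarrow L_{3}^{f}\bS.
\]
Then $S_{c}\sma M_{3}^{f}\Phi_{c}\simeq 0$, so $S_{c}\to S_{c}\sma S_{c}$ is
an equivalence and $S_{c}\sma-$ is a smashing localization. The spectrum
$S_{c}$ is $L_{3}^{f}$-local, and $\bS\to S_{c}$ is an $E(3)$-equivalence.
Thus $L_{3}^{f}\to L_{3}$ factors through this localization. Finally,
$S_{c}\sma Z_{c}\simeq Z_{c}$, while $S_{c}\sma Z_{c'}\simeq 0$ for
$c'\neq c$. The localizations are therefore distinct.
\end{proof}

\end{document}
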